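\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Pp}{\mathcal P}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}

\title{Conformal lenses and Funk volumes of symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that among symmetric convex bodies in $\R^n$ the Hanner polytopes, and no others, minimize the Holmes--Thompson volume of Funk balls of any given radius. This was conjectured by Faifman, Vernicos and Walsh. The symmetric Mahler inequality is the limit of small radii and Kalai's flag inequality is the limit of large radii. The proof extends the conformal lens argument of OpenAI's recent solution of Mahler's conjecture, and gives a Mahler inequality with arbitrary weights. We also obtain a stability estimate of optimal order, and a sharp inequality for bodies without symmetry whose extremals are the simplices.
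\end{abstract}

\maketitle

\section{Introduction}

By a \emph{convex body} we mean a convex compact set $K\subset\R^n$ with interior points, and we call it \emph{symmetric} when $K=-K$. Its volume is $|K|$ and its support function is $h_K(y)=\max_{x\in K}\ip xy$. If $0\in\inte K$, the polar body is $K^\circ=\{h_K\le1\}$, and for $z\in\inte K$ we put $K^z=(K-z)^\circ$. The Euclidean unit ball is $B_2^n$. The \emph{Hanner polytopes} form the smallest class of bodies that contains $[-1,1]$ and is closed under Cartesian products, polarity and linear isomorphisms. Mahler \cite{Mah} asked whether the \emph{volume product} of a symmetric convex body always satisfies
\begin{equation}\label{eq:mahler}
\Pp(K)=|K||K^\circ|\ge\frac{4^n}{n!},
\end{equation}
the right hand side being its value on Hanner polytopes. For a long time this was known only in special cases, such as the plane, unconditional bodies \cite{SR,Meyer} and zonoids \cite{Reisner}, near Hanner polytopes \cite{NPRZ,Kim}, or up to a factor $c^n$ \cite{BM,Kup}. Iriyeh and Shibata \cite{IS} settled dimension three. Fradelizi, Hubard, Meyer, Rold\'an-Pensado and Zvavitch \cite{FHMRZ} shortened their proof and added a stability theorem, and another proof was found in \cite{CLXX}. In 2026 OpenAI \cite{OAI} proved \eqref{eq:mahler} in every dimension, with equality only for Hanner polytopes.

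The volume product is the first member of a one-parameter family of invariants. The \emph{Funk geometry} of $K$ is the Finsler metric on $\inte K$ whose unit ball at $x$ is $K-x$. Its forward balls and its Holmes--Thompson volume are
\[
B_K(p,R)=p+(1-e^{-R})(K-p),\qquad \Vol_K(U)=\frac1{|B_2^n|}\int_U|K^x|\,dx .
\]
If $K$ is symmetric and $\la=1-e^{-R}$, then $\Vol_K(B_K(0,R))=\la^n\Pp_\la(K)/|B_2^n|$, where
\begin{equation}\label{eq:def}
\Pp_\la(K)=\int_K|K^{\la x}|\,dx=\int_K\int_{K^\circ}\frac{dy\,dx}{(1-\la\ip xy)^{n+1}} .
\end{equation}
Thus $\Pp_0=\Pp$. Faifman, Vernicos and Walsh \cite[Conjecture 1.1]{FVW} conjectured that Hanner polytopes minimize $\Pp_\la$ for every $\la$, and proved this among unconditional bodies. We prove it for all symmetric bodies. Set
\[
M_\la=\int_{-1}^1\frac{2\,dt}{1-\la t},\qquad\text{so that } M_0=4\ \text{ and }\ M_\la=\frac2\la\log\frac{1+\la}{1-\la}\ \text{ for }0<\la<1 .
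\]

\begin{thm}\label{thm:main}
Let $K\subset\R^n$ be a symmetric convex body and let $0\le\la<1$. Then
\[
\Pp_\la(K)\ge\frac{M_\la^n}{n!},
\]
with equality exactly when $K$ is a Hanner polytope. Moreover, for all $p\in\inte K$ and $R>0$,
\[
\Vol_K(B_K(p,R))\ge\frac{2^n}{n!\,|B_2^n|}\big(\log(2e^R-1)\big)^n,
\]
with equality exactly when $K$ is a Hanner polytope and $p=0$.
\end{thm}

The case $\la=0$ is the theorem of \cite{OAI}, which for $n=3$ is the main theorem of \cite{IS,FHMRZ}. At the other end, for a polytope $P$ the quantity $(n!)^2|B_2^n|R^{-n}\Vol_P(B_P(0,R))$ tends to the number of flags of $P$ as $R\to\infty$ \cite[Theorem 1.2]{FVW}. Hence Theorem \ref{thm:main} also contains Kalai's conjecture that a symmetric polytope has at least $2^nn!$ flags, which Winter \cite{Win} recently deduced from \eqref{eq:mahler}. As far as we know, only these two limits were available for general symmetric bodies.

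Our method builds on \cite{OAI}. Lemma \ref{lem:bases}, the passage from boundary probabilities to volumes of simplices, and the plan of the equality case all come from there. That paper works with one explicit planar domain. We construct a domain for each pair of weights, which leads to a general weighted inequality, and we show that the domain attached to Funk geometry is convex. The stability argument is new.

Section \ref{sec:lens} constructs these domains. Section \ref{sec:main} contains the weighted inequality (Theorem \ref{thm:weighted}), the inequalities of Theorem \ref{thm:main}, and a sharp inequality for arbitrary convex bodies (Theorem \ref{thm:simplex}). The equality case is treated in Section \ref{sec:equality} and stability (Theorem \ref{thm:stab}) in Section \ref{sec:stability}. Conjecture 1.1 of \cite{FVW} has a second part, on bodies without symmetry, which we do not prove; see Remark \ref{rm:open}.

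\section{A lens with prescribed harmonic measure}\label{sec:lens}

Gross \cite{Gross} showed how to prescribe the distribution of the real part of a conformal map on the unit circle, and the lens of \cite{OAI} is his example for the uniform distribution. We need to prescribe the distributions on the upper and on the lower boundary separately.

Let $\alpha<0<\beta$. We say that continuous functions $w_+,w_-:[\alpha,\beta]\to(0,\infty)$ are \emph{centered weights of mass $M$} if
\[
\int_\alpha^\beta t\,(w_++w_-)\,dt=0\qquad\text{and}\qquad\int_\alpha^\beta(w_++w_-)\,dt=M .
\]
The open unit disk is denoted by $\D$.

\begin{proposition}\label{prop:lens}
Given centered weights of mass $M$, there are continuous functions $c_\pm:[\alpha,\beta]\to\R$, equal at the endpoints and with $c_-<c_+$ on $(\alpha,\beta)$, and a continuous map $F:\overline\D\to\C$ with $F(0)=0$, such that:
\begin{itemize}
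\item $F$ maps $\D$ biholomorphically onto the \emph{lens} $D=\{t+is:\ \alpha<t<\beta,\ c_-(t)<s<c_+(t)\}$;
\item $F$ sends the normalized arc length of $\partial\D$ to the sum of the two measures $w_\pm(t)\,dt/M$ carried by the graphs of $c_\pm$.
\end{itemize}
If $w_\pm$ are real analytic, then so are $c_\pm$ on $(\alpha,\beta)$, and each line through $0$ meets $\partial D$ in a countable set.
\end{proposition}

\begin{proof}
Let $\theta_0=\frac{2\pi}M\int w_+$. Define a $2\pi$-periodic Lipschitz function $T$ by $T(0)=\beta$ and
\begin{equation}\label{eq:T}
T'=-\frac M{2\pi w_+(T)}\ \text{ on }(0,\theta_0),\qquad T'=\frac M{2\pi w_-(T)}\ \text{ on }(\theta_0,2\pi).
\end{equation}
It decreases from $\beta$ to $\alpha$ and then increases back to $\beta$. Its mean is zero because the weights are centered, and its Fourier series converges absolutely because $T'\in L^2$. So
\[
F(\zeta)=2\sum_{k\ge1}\widehat T(k)\zeta^k
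\]
is continuous on $\overline\D$, holomorphic in $\D$, and satisfies $F(0)=0$ and $\operatorname{Re}F(e^{i\theta})=T(\theta)$. The curve $\Gamma=F(\partial\D)$ therefore runs along the graph of a continuous function $c_+$ from right to left, and returns along the graph of a continuous function $c_-$. The second assertion follows from \eqref{eq:T}.

The winding number of $\Gamma$ about a point $t+is\notin\Gamma$ is $1$ if $c_-(t)<s<c_+(t)$, is $-1$ if $c_+(t)<s<c_-(t)$, and is $0$ otherwise. It counts the preimages of that point, so $c_-\le c_+$, each point of $D$ has exactly one preimage, and $F(\D)\subset D\cup\Gamma$. No point of $\Gamma$ is interior to $D\cup\Gamma$, and $F(\D)$ is open. Thus $F$ is a biholomorphism from $\D$ onto $D$. In particular $D$ is connected and $\Gamma\subset\overline D$, which forces $c_-<c_+$ on all of $(\alpha,\beta)$.

If the weights are real analytic, then $T$ is real analytic on the two open arcs and $F$ extends holomorphically across them. Hence $c_\pm$ are real analytic on $(\alpha,\beta)$. Since $0\in D$ we have $c_\pm(0)\ne0$. So for every real $\gamma$ the functions $c_\pm(t)-\gamma t$ have countably many zeros. The vertical line through $0$ meets $\Gamma$ twice.
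\end{proof}

The \emph{Funk weights} are
\[
w_\pm(t)=\frac1{1\mp\la t},\qquad -1\le t\le1 .
\]
They are centered and have mass $M_\la$. The inequality in Theorem \ref{thm:main} needs nothing more about their lens. For equality and stability we need to know its shape.

\begin{lemma}\label{lem:funklens}
For the Funk weights $c_-(t)=-c_+(-t)$. The function $c(t)=c_+(t)-c_+(1)t$ vanishes at $\pm1$, satisfies $c''<0$ on $(-1,1)$, and
\begin{equation}\label{eq:tip}
c\big(\pm(1-\delta)\big)\sim\kappa_\pm\,\delta\log\frac1\delta\quad\text{as }\delta\downarrow0,\qquad\text{where }\kappa_\pm=\frac2{\pi(1\mp\la)} .
\end{equation}
\end{lemma}

\begin{proof}
Write $M=M_\la$. Here $\theta_0=\pi$ and $T(\theta+\pi)=-T(\theta)$, so $F$ is odd and $c_-(t)=-c_+(-t)$. In particular $c_+(-1)=c_-(-1)=-c_+(1)$, and $c(\pm1)=0$.

Put $a=\la M/2\pi$. By \eqref{eq:T}, $T'=\mp\frac M{2\pi}(1\mp\la T)$ on the two arcs, so $T''=aT'$ on both. The derivative $T'$ jumps by $-M/\pi$ at $0$ and by $M/\pi$ at $\pi$. Hence $T''-aT'=\frac M\pi(\delta_\pi-\delta_0)$ as distributions. With $\partial=i\zeta\frac d{d\zeta}$, a comparison of Fourier coefficients gives
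\[
\partial^2F-a\,\partial F=-\frac{2M}{\pi^2}\,\frac\zeta{1-\zeta^2}.
\]
On the upper arc, $U(\theta)=\operatorname{Im}F(e^{i\theta})=c_+(T(\theta))$ therefore satisfies $U''-aU'=-M/(\pi^2\sin\theta)$. For $t=T(\theta)$ with $0<\theta<\pi$ we obtain
\[
c''(t)=\frac{U''T'-U'T''}{(T')^3}=\frac{U''-aU'}{(T')^2}=-\frac4{M(1-\la t)^2\sin\theta}<0 .
\]
If $t=\pm(1-\delta)$ and $\delta\downarrow0$, then \eqref{eq:T} gives $\sin\theta\sim2\pi\delta/(M(1\mp\la))$, so that $c''(t)\sim-\kappa_\pm/\delta$. Two integrations yield \eqref{eq:tip}.
\end{proof}

\section{A weighted Mahler inequality and the volume of Funk balls}\label{sec:main}

\begin{thm}\label{thm:weighted}
Let $w_\pm$ be centered weights of mass $M$ on $[\alpha,\beta]$, and let $S$ be a compact set spanning $\R^n$. Put
\[
A=\{x\in\R^n:\ \alpha\le\ip bx\le\beta\ \text{ for all }b\in S\},\qquad
Q_x=\conv\big\{w_+(\ip bx)\,b,\ -w_-(\ip bx)\,b:\ b\in S\big\}.
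\]
Then
\[
\int_A|Q_x|\,dx\ge\frac{M^n}{n!}.
\]
\end{thm}

Equality holds whenever $S$ is a basis. Constant weights on $[-1,1]$ give \eqref{eq:mahler}.

We use one result from complex analysis. Let $\Omega\subset\C^n$ be a pseudoconvex open set containing $0$, and let $f:\Omega\to\C^m$ be holomorphic and vanish only at $0$. Suppose that $|f(z)|/|z|^k$ lies between two positive constants near $0$, and that $\{|f|\le s\}$ is compact for each $s<1$. Then
\begin{equation}\label{eq:lelong}
\int_{\{|f|<1\}}\ \sum_{|I|=n}\Big|\det\Big(\frac{\partial f_i}{\partial z_l}\Big)_{i\in I,\,1\le l\le n}\Big|^2\,dV\ge\frac{(\pi k)^n}{n!},
\end{equation}
where $dV$ is Lebesgue measure. This belongs to Demailly's theory of generalized Lelong numbers \cite[Chapter III, \S5 and Theorem 7.1]{Dem}. Indeed, by the Cauchy--Binet formula the integrand is the determinant of the complex Hessian of $|f|^2$. Its integral over $\{|f|<s\}$, divided by $s^{2n}$, is nondecreasing in $s$. The limit as $s\to0$ does not change if $|f|$ is replaced by $|z|^k$, and then the quotient is $(\pi k)^n/n!$ for all $s$.

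For the next two lemmas we fix real analytic centered weights, their lens $D=F(\D)$, and a finite family $S=(b_1,\dots,b_m)$ spanning $\R^n$. We extend $\ip b\cdot$ complex linearly, and we call $I\subset\{1,\dots,m\}$ a \emph{basis} if $(b_i)_{i\in I}$ is a basis of $\R^n$. For a basis $I$ and $\zeta\in\overline\D^I$, let $z_I(\zeta)\in\C^n$ solve $\ip{b_i}z=F(\zeta_i)$, $i\in I$. Define
\[
E_I=\{\zeta\in\overline\D^I:\ \ip{b_j}{z_I(\zeta)}\in\overline D\ \text{ for all }j\},
\]
and let $p_I$ be the probability that a uniform point of the torus $(\partial\D)^I$ lies in $E_I$. The following is the boundary feasibility lemma of \cite{OAI}; we include its short proof.

\begin{lemma}[\cite{OAI}]\label{lem:bases}
$\sum_Ip_I\ge1$, the sum being over all bases.
\end{lemma}

\begin{proof}
Let $\Omega=\{z:\ip{b_j}z\in D\text{ for all }j\}$ and $g_j(z)=F^{-1}(\ip{b_j}z)$. Since the $b_j$ span, $f=(g_1^k,\dots,g_m^k)$ satisfies the hypotheses of \eqref{eq:lelong}, and only bases contribute to the sum there. For a basis $I$, the map $z\mapsto(g_i(z))_{i\in I}$ is injective from $\Omega$ into $E_I$. Change to these variables and write them as $\zeta_i=u_i^{1/2k}e^{i\theta_i}$. The $I$-th term of \eqref{eq:lelong} is then at most
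\[
\int_{E_I\cap\{\sum|\zeta_i|^{2k}<1\}}\prod_{i\in I}k^2|\zeta_i|^{2k-2}\,dV
=\Big(\frac k2\Big)^n\int_{\{u_i>0,\ \sum u_i<1\}}\int_{[0,2\pi]^I}\mathbf 1_{E_I}\big((u_i^{1/2k}e^{i\theta_i})_i\big)\,d\theta\,du .
\]
The set $E_I$ is closed. By the reverse Fatou lemma, the upper limit of the last double integral as $k\to\infty$ is at most $(2\pi)^np_I/n!$. Divide \eqref{eq:lelong} by $k^n$ and let $k\to\infty$.
\end{proof}

Let $I$ be a basis and $\eps\in\{+,-\}^I$. If $\ip{b_i}x\in[\alpha,\beta]$ for all $i\in I$, define $Y_{I,\eps}(x)\in\R^n$ by
\[
\ip{b_i}{Y_{I,\eps}(x)}=c_{\eps_i}(\ip{b_i}x),\qquad i\in I .
\]
We call $(I,\eps)$ \emph{admissible at} $x\in A$ if $Y_{I,\eps}(x)$ belongs to the polytope
\[
L_x=\{Y\in\R^n:\ c_-(\ip{b_j}x)\le\ip{b_j}Y\le c_+(\ip{b_j}x)\ \text{ for all }j\}.
\]
We call $S$ \emph{generic} if for all $(I,\eps)$ and all $j\notin I$ the set of $x$ with $\ip{b_j}{x+iY_{I,\eps}(x)}\in\partial D$ has measure zero.

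\begin{lemma}\label{lem:cones}
The family $(s_jb_j)_j$ is generic for almost every $s\in(0,\infty)^m$. If $S$ is generic, then for almost every $x\in A$ the open cones $\{\sum_{i\in I}r_i\eps_ib_i:r_i>0\}$ of the pairs admissible at $x$ are disjoint. Moreover
\begin{equation}\label{eq:count}
\int_A\ \sum_{(I,\eps)\text{ admissible at }x}|\det(b_i)_{i\in I}|\prod_{i\in I}w_{\eps_i}(\ip{b_i}x)\,dx\ge M^n .
\end{equation}
\end{lemma}

\begin{proof}
Fix $I$, $\eps$, $j\notin I$, the factors $(s_i)_{i\in I}$ and $x$. The vector $Y=Y_{I,\eps}(x)$ of the scaled family does not depend on $s_j$. By Proposition \ref{prop:lens}, and because $0\notin\partial D$, only countably many $s_j$ satisfy $s_j\ip{b_j}{x+iY}\in\partial D$. Fubini's theorem gives the first claim.

Let $(I,\eps)$ be admissible at $x$ and let $y$ lie in its open cone. Then $Y_{I,\eps}(x)$ is the only point at which $\ip y\cdot$ attains its maximum on $L_x$. If $S$ is generic, then for almost every $x$ exactly $n$ of the $2m$ inequalities defining $L_x$ are equalities at this point, and they determine $(I,\eps)$. So $y$ determines $(I,\eps)$.

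Finally, by Proposition \ref{prop:lens}, the numbers $F(\zeta_i)$ for a uniform point $\zeta$ of the torus have the form $t_i+ic_{\eps_i}(t_i)$, where $(\eps,t)$ has density $M^{-n}\prod w_{\eps_i}(t_i)$. Substitute $t_i=\ip{b_i}x$. Then $z_I(\zeta)=x+iY_{I,\eps}(x)$, and $\zeta\in E_I$ means that $x\in A$ and $(I,\eps)$ is admissible at $x$. The left hand side of \eqref{eq:count} is therefore $M^n\sum_Ip_I$, and Lemma \ref{lem:bases} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
Suppose first that the weights are real analytic and that $S$ is finite and generic. The summand in \eqref{eq:count} is $n!$ times the volume of the simplex with vertices $0$ and $\eps_iw_{\eps_i}(\ip{b_i}x)b_i$, $i\in I$. These simplices lie in $Q_x$, and for almost every $x$ their interiors are disjoint. This proves the theorem in that case.

By Lemma \ref{lem:cones}, a compact spanning set $S$ is a Hausdorff limit of finite generic families. The corresponding bodies $A$ converge, and so do the bodies $Q_x$ for each $x$ interior to the limit. Bounded convergence removes the assumption on $S$. Lastly, both sides of the inequality are continuous under uniform convergence of the weights. We may approximate $w_\pm$ by polynomials and restore the centering by adding a small multiple of $t$ to $w_+$.
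\end{proof}

\begin{proof}[Proof of the inequalities of Theorem \ref{thm:main}]
For $z\in\inte K$ we have $K^z=\{y:h_K(y)-\ip zy\le1\}$. Hence
\begin{equation}\label{eq:polar}
K^z=\Big\{\frac b{1-\ip bz}:\ b\in K^\circ\Big\},\qquad n!\,|K^z|=\int_{\R^n}e^{-h_K(y)+\ip zy}\,dy .
\end{equation}
The map $b\mapsto b/(1-\ip bz)$ has Jacobian $(1-\ip bz)^{-n-1}$, which explains the second equality in \eqref{eq:def}. Apply Theorem \ref{thm:weighted} to $S=K^\circ$ and the Funk weights. Then $A=K$ and $Q_x=K^{\la x}$, so $\Pp_\la(K)\ge M_\la^n/n!$.

Now let $\la=1-e^{-R}$ and $p\in\inte K$. By \eqref{eq:polar} and the symmetry $(x,y)\mapsto(-x,-y)$,
\[
n!\,|B_2^n|\Vol_K(B_K(p,R))=\la^n\int_K\int_{\R^n}e^{-h_K(y)+\la\ip xy}\cosh\big((1-\la)\ip py\big)\,dy\,dx .
\]
The right hand side is smallest at $p=0$ and only there. Since $\la M_\la=2\log(2e^R-1)$, the second statement of Theorem \ref{thm:main}, including its equality case, reduces to the first.
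\end{proof}

Theorem \ref{thm:weighted} assumes no symmetry, and it has a sharp consequence for arbitrary convex bodies. Let $d_K$ be the Hilbert metric on $\inte K$, that is, half the logarithm of the cross ratio, and let $B^{\rm H}_K(p,s)$ denote its balls. We continue to measure sets with the Funk volume $\Vol_K$.

\begin{thm}\label{thm:simplex}
For every convex body $K\subset\R^n$, every $p\in\inte K$ and every $r>0$,
\[
\int_0^r\Vol_K\big(B^{\rm H}_K(p,s)\big)\,ds\ge\frac{2^nr^{n+1}}{n!\,|B_2^n|},
\]
with equality exactly when $K$ is a simplex.
\end{thm}

\begin{proof}
Let $C\subset\R^{n+1}$ be the cone over $K\times\{1\}$ and let $C^*=\{b:\ip bX\ge0\text{ for all }X\in C\}$. Put $v=(p,1)$ and
\[
S=\{b\in C^*:\ip bv=1\},\qquad J=\{X:\ 1\le\ip bX\le e^{2r}\text{ for all }b\in S\},\qquad G_X=\{b\in C^*:\ip bX\le1\}.
\]
For $X=s(x,1)$ with $s>0$ and $x\in\inte K$, \eqref{eq:polar} gives $(n+1)!\,|G_X|=\int_{C^*}e^{-\ip bX}db=n!\,s^{-n-1}|K^x|$. The ratio of the maximum to the minimum of $\ip b{(x,1)}$ over $b\in S$ is $e^{2d_K(p,x)}$. So the set of $s$ with $s(x,1)\in J$ has measure $2(r-d_K(p,x))_+$ for $ds/s$, and
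\begin{equation}\label{eq:cone}
(n+1)!\int_J|G_X|\,dX=2\,n!\,|B_2^n|\int_0^r\Vol_K\big(B^{\rm H}_K(p,s)\big)\,ds .
\end{equation}
Let $\ell=(e^{2r}-1)/2r$. The weights $w_\pm(t)=1/(\ell+t)$ on $[1-\ell,e^{2r}-\ell]$ are centered and have mass $4r$. Theorem \ref{thm:weighted} in $\R^{n+1}$, in the variable $X-\ell v$, gives
\[
\int_J|\conv(G_X\cup-G_X)|\,dX\ge\frac{(4r)^{n+1}}{(n+1)!}.
\]
By a theorem of Rogers and Shephard \cite{RS}, a convex body $G\subset\R^d$ containing $0$ satisfies $|\conv(G\cup-G)|\le2^d|G|$, with equality only for simplices with a vertex at $0$. Hence \eqref{eq:cone} is at least $(2r)^{n+1}$, and equality forces $K$ to be a simplex. Conversely, for a simplex we may choose coordinates with $C=\R_+^{n+1}$ and $v=(1,\dots,1)$. Then \eqref{eq:cone} equals $\int_{[1,e^{2r}]^{n+1}}\prod dX_i/X_i=(2r)^{n+1}$.
\end{proof}

\begin{remark}
As $r\to0$, Theorem \ref{thm:simplex} becomes Makai's inequality $|L||(L-L)^\circ|\ge(n+1)/n!$ for $L=K^p$, which Lian and Xue \cite{LX} derived from \eqref{eq:mahler}.
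\end{remark}

\section{Equality case}\label{sec:equality}

From now on $\la\in[0,1)$ is fixed and $c$ is the function of Lemma \ref{lem:funklens}. Following \cite{OAI}, we read the admissible cones as solutions of a linear program with cost $c$, and show that for an extremal body these solutions also realize the norm. Near the apex of a bipyramid the cost is almost linear, and there this property becomes an intersection property of balls.

By \eqref{eq:def}, $\Pp_\la$ is invariant under linear isomorphisms and under polarity. By \eqref{eq:polar},
\begin{equation}\label{eq:exp}
n!\,\Pp_\la(K)=\int_K\int_{\R^n}e^{-h_K(y)+\la\ip xy}\,dy\,dx ,
\end{equation}
and this expression is multiplicative under Cartesian products. It equals $M_\la$ for $[-1,1]$. So Hanner polytopes give equality in Theorem \ref{thm:main}, as was shown in \cite{FVW}.

Let $K$ be a symmetric convex body. A \emph{representation} of $y\in\R^n$ is a finite sum $y=\sum r_ib_i$ with $r_i\ge0$ and $b_i\in K^\circ$. Its \emph{mass} is $\sum r_i$, which is at least $h_K(y)$. Its \emph{cost} at $x\in K$ is $\sum r_ic(\ip{b_i}x)$. We call it \emph{tight at $x$} if it has $n$ terms and there is $Y\in\R^n$ such that
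\begin{equation}\label{eq:tight}
\ip bY\le c(\ip bx)\quad\text{for all }b\in K^\circ,\qquad\text{with equality for }b=b_1,\dots,b_n .
\end{equation}
A tight representation has cost $\ip yY$, so no representation of $y$ is cheaper. Also $Y\in(\max c)K$. Consequently, when $K$, $x$ and $y$ converge, tight representations of bounded mass have a subsequence converging to a tight representation.

\begin{proposition}\label{prop:rho}
There is a Borel function $\rho_K:K\times\R^n\to[0,\infty]$ with the following properties. If $\rho_K(x,y)<\infty$, then $y$ has a representation of mass $\rho_K(x,y)$ that is tight at $x$. In particular $\rho_K(x,y)\ge h_K(y)$. Moreover,
\begin{equation}\label{eq:deficit}
\int_K\int_{\R^n}\big(e^{-h_K(y)}-e^{-\rho_K(x,y)}\big)e^{\la\ip xy}\,dy\,dx\le n!\,\Pp_\la(K)-M_\la^n .
\end{equation}
\end{proposition}

\begin{proof}
Take finite families $S_k\subset K^\circ$, generic for the Funk weights, that converge to $K^\circ$ in the Hausdorff metric. The corresponding bodies $A_k$ contain $K$ and converge to it. For $x\in A_k$ let $\rho_k(x,y)$ be the least value of $\sum r_i$ over all expressions $y=\sum_{i\in I}r_i\eps_ib_i$ with $r_i>0$ and $(I,\eps)$ admissible at $x$. If there is none, put $\rho_k(x,y)=\infty$. The integral of $e^{-\sum r_i+\la\ip xy}$ over the cone of $(I,\eps)$ is the summand in \eqref{eq:count}. Lemma \ref{lem:cones} thus gives
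\[
\int_{A_k}\int_{\R^n}e^{-\rho_k(x,y)+\la\ip xy}\,dy\,dx\ge M_\la^n .
\]
The integrand is at most $e^{-(1-\la)h_K(y)}$, since $\rho_k(x,y)$ dominates both $\ip xy$ and $h_K(y)$. Put $\rho_K=\liminf\rho_k$ on $K\times\R^n$. The reverse Fatou lemma and \eqref{eq:exp} give \eqref{eq:deficit}.

If $(I,\eps)$ is admissible at $x$, then by Lemma \ref{lem:funklens} the vector $Y=Y_{I,\eps}(x)-c_+(1)x$ satisfies $\ip bY\le c(\ip bx)$ for all $b\in\pm S_k$, with equality at the vectors $\eps_ib_i$. These vectors $Y$ stay bounded as $k\to\infty$. If $\rho_K(x,y)<\infty$, we pass to the limit along a subsequence on which $\rho_k(x,y)\to\rho_K(x,y)$, and obtain \eqref{eq:tight}.
\end{proof}

We also need the theorem of Hansen and Lima \cite[Corollary 7.4]{HL}: if in a finite dimensional real normed space any three pairwise intersecting closed balls have a common point, then the unit ball is a Hanner polytope.

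\begin{proof}[Proof of the equality case of Theorem \ref{thm:main}]
Assume that $n!\,\Pp_\la(K)=M_\la^n$. Write $B=K^\circ$ and $\|\cdot\|=h_K$. The bipyramid $\widehat K=(B\times[-1,1])^\circ$ gives equality in dimension $n+1$. By Proposition \ref{prop:rho}, for almost every $(\hat x,\hat y)\in\widehat K\times\R^{n+1}$ the vector $\hat y$ has a representation of mass $h_{\widehat K}(\hat y)$ that is tight at $\hat x$. Taking limits, this holds for every $(\hat x,\hat y)$.

Let $y\in\R^n$, let $r_1,r_2>0$ satisfy $r_1+r_2=\|y\|$, and put $J=r_1B\cap(y+r_2B)$. We claim that for $e\ge0$,
\begin{equation}\label{eq:balls}
(r_1+e)B\cap\big(y+(r_2+e)B\big)\subset J+eB .
\end{equation}
Fix $q$ in the left hand side and $a\in\inte K$. For small $\eta>0$ take $\hat x=(\eta a,1-\eta)\in\widehat K$ and $\hat y=(y,r_1-r_2)$, so that $h_{\widehat K}(\hat y)=r_1+r_2$. By \eqref{eq:tip}, uniformly in $b\in B$,
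\begin{equation}\label{eq:linear}
c\big(\ip{(b,\pm1)}{\hat x}\big)=\eta\log\tfrac1\eta\,\big(\kappa_\pm(1\mp\ip ab)+o(1)\big).
\end{equation}
Start from a tight representation of $\hat y$ of mass $r_1+r_2$, and replace each point $(b,\sigma)$ in it by the convex combination of $(b,1)$ and $(b,-1)$ that equals it. The mass is unchanged and, as $c$ is concave, the cost does not increase. The terms at height $1$ now have total mass $r_1$ and those at height $-1$ have total mass $r_2$. They add up to $(q_\eta,r_1)$ and $(y-q_\eta,-r_2)$ respectively, where $q_\eta\in J$. This representation is at most as expensive as
\[
\hat y=(r_1+e)\Big(\frac q{r_1+e},1\Big)+(r_2+e)\Big(\frac{y-q}{r_2+e},-1\Big).
\]
By \eqref{eq:linear} this means that
\[
\kappa_+(r_1-\ip a{q_\eta})+\kappa_-(r_2+\ip a{y-q_\eta})\le\kappa_+(r_1+e-\ip aq)+\kappa_-(r_2+e+\ip a{y-q})+o(1),
\]
that is, $\ip aq\le\ip a{q_\eta}+e+o(1)$. Hence $\ip aq\le h_J(a)+e$ for all $a\in\inte K$, and so for all $a\in K$. Since $h_B=1$ on $\partial K$, we get $q\in J+eB$, proving \eqref{eq:balls}.

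Now let three balls $z_i+s_iB$ intersect pairwise. Define $r_1,r_2,r_3\ge0$ by $r_i+r_j=\|z_i-z_j\|$ for $i\ne j$. There is a point $z$ with $\|z-z_i\|\le r_i$ for all $i$. Indeed, if some $r_i$ vanishes take $z=z_i$. Otherwise translate $z_1$ to $0$ and use \eqref{eq:balls} with $y=z_2$, $q=z_3$ and $e=r_3$. If $s_i\ge r_i$ for all $i$, then $z$ lies in the three balls. If, say, $s_1<r_1$, then $s_j\ge r_j+(r_1-s_1)$ for $j=2,3$. Moving $z$ towards $z_1$ by a distance of at most $r_1-s_1$ then gives a common point. By the theorem of Hansen and Lima $B$ is a Hanner polytope, and so is $K$.
\end{proof}

\section{Stability}\label{sec:stability}

We now show that the deficit in Theorem \ref{thm:main} controls the distance to the extremal bodies. For symmetric convex bodies $K$ and $L$, the Banach--Mazur distance $d_{BM}(K,L)$ is the least $d\ge1$ such that $L\subset TK\subset dL$ for some linear map $T$. By John's theorem it is at most $n$, and every sequence of symmetric convex bodies has a subsequence whose linear images converge to a convex body.

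\begin{thm}\label{thm:stab}
For $n\ge1$ and $0\le\la<1$ there is a constant $C=C(n,\la)$ with the following property. If a symmetric convex body $K\subset\R^n$ and $\delta\ge0$ satisfy $\Pp_\la(K)\le(1+\delta)M_\la^n/n!$, then some Hanner polytope $H$ satisfies
\[
d_{BM}(K,H)\le1+C\delta .
\]
\end{thm}

The linear order cannot be improved: if $H\subset K\subset(1+d)H$ with $d$ small, then \eqref{eq:def} gives $\Pp_\la(K)\le(1+d)^n\Pp_{(1+d)\la}(H)=(1+O(d))\Pp_\la(H)$. For $n=3$ and $\la=0$ the theorem is in \cite{FHMRZ}. For $\la=0$ and any $n$, the compactness argument of that paper derives it from \cite{OAI} and Kim's local theorem \cite{Kim}. For $\la>0$ no local theorem is available, and we use \eqref{eq:deficit} instead.

We first identify the cheapest representations over a Hanner polytope. In the next lemma representations are viewed as positive measures with finite support.

\begin{lemma}\label{lem:order}
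Let $B$ be a Hanner polytope with norm $\|\cdot\|$, let $t$ be a linear form with maximum $h$ on $B$, and let $y\in\R^n$. There is a measure $\mu$ on $B$ of mass $\|y\|$ with $\int b\,d\mu=y$ such that
\[
\int\psi(t(b))\,d\nu\le\int\psi(t(b))\,d\mu+(N-\|y\|)\,\frac{\psi(h)+\psi(-h)}2
\]
for every convex $\psi:\R\to\R$ and every measure $\nu$ on $B$ of mass $N$ with $\int b\,d\nu=y$.
\end{lemma}

\begin{proof}
For $B=[-1,1]$ take $\mu=|y|\delta_{\operatorname{sign}y}$ and bound $\psi\circ t$ by its chord. In higher dimension $B$ is, up to a linear map, either $\conv(B_1\cup B_2)$ or $B_1\times B_2$, for Hanner polytopes $B_i$ in complementary subspaces. Let $y_i,t_i,h_i$ be the data in these subspaces, and let $\mu_i$ be given by induction.

In the first case take $\mu=\mu_1+\mu_2$. By convexity we may assume that $\nu$ is carried by $B_1\cup B_2$. It remains to apply the induction hypothesis to both parts and to note that $\psi(h_i)+\psi(-h_i)\le\psi(h)+\psi(-h)$.

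In the second case $t=t_1+t_2$, $h=h_1+h_2$ and $\|y\|=\max\|y_i\|$. Choose $v_i\in B_i$ with $t_i(v_i)=h_i$, and for $N\ge\|y\|$ put
\[
\mu_i^N=\mu_i+\tfrac12(N-\|y_i\|)(\delta_{v_i}+\delta_{-v_i}).
\]
Write $\mu_i^N$ as the image of Lebesgue measure under a step function $\beta_i:[0,N]\to B_i$ for which $t_i\circ\beta_i$ is nondecreasing. Let $\mu^N$ be the image of Lebesgue measure under $(\beta_1,\beta_2)$, and let $\mu=\mu^{\|y\|}$. The distribution of $t$ under $\mu^N$ is its distribution under $\mu$ plus $\frac12(N-\|y\|)(\delta_h+\delta_{-h})$. So we must prove that $\int\psi(t)\,d\nu\le\int\psi(t)\,d\mu^N$. Affine functions give equality, so it is enough to treat $\psi=(\cdot-\tau)_+$. By monotonicity we can write $\tau=\tau_1+\tau_2$ so that $t_1\circ\beta_1-\tau_1$ and $t_2\circ\beta_2-\tau_2$ never have opposite signs. The induction hypothesis, applied to the marginals of $\nu$, gives
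\[
\int(t-\tau)_+\,d\nu\le\sum_{i=1}^2\int(t_i-\tau_i)_+\,d\nu\le\sum_{i=1}^2\int(t_i-\tau_i)_+\,d\mu_i^N=\int(t-\tau)_+\,d\mu^N .\qedhere
\]
\end{proof}

If $u$ is a vertex of a Hanner polytope $H$ and $v$ is a vertex of $H^\circ$, then $\ip uv=\pm1$, as one sees by induction. We write $u\sim v$ when $\ip uv=1$. The normal cone of $H^\circ$ at $v$ is generated by the vertices $u\sim v$, and the same holds with $H$ and $H^\circ$ exchanged.

\begin{lemma}\label{lem:contact}
Let symmetric convex bodies $K_j$ converge to a Hanner polytope $H$. Suppose that $n!\,\Pp_\la(K_j)-M_\la^n=o(d_j)$, where $(d_j)$ is positive and bounded. After passing to a subsequence, there are points $a_u^j\in K_j$ for the vertices $u$ of $H$, and points $b_{uv}^j\in K_j^\circ$ for the pairs $u\sim v$, such that:
\begin{enumerate}
\item $a_{-u}^j=-a_u^j$, $a_u^j\to u$, $b_{uv}^j\to v$ and $\ip{a_u^j}{b_{uv}^j}=1-o(d_j)$;
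\item $b_{uv}^j$ maximizes $\ip{\xi_{uv}^j}\cdot$ on $K_j^\circ$, where $\xi_{uv}^j$ converges to an interior point of the normal cone of $H^\circ$ at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide \eqref{eq:deficit} by $d_j$ and pass to a subsequence along which the integrand tends to $0$ almost everywhere. Then for almost every $(x,y)\in H\times\R^n$,
\begin{equation}\label{eq:good}
\rho_{K_j}(x,y)-h_{K_j}(y)=o(d_j).
\end{equation}
It suffices to treat one vertex $u$ from each opposite pair and to change signs for the other. Choose $y$ interior to the normal cone of $H$ at $u$ such that \eqref{eq:good} holds for almost every $x\in H$. Take $a_u^j\in K_j$ with $\ip{a_u^j}y=h_{K_j}(y)$. Then $a_u^j\to u$.

Given $v\sim u$, choose $x\in\inte H$ satisfying \eqref{eq:good} such that $v$ is the only maximizer of $t=\ip\cdot x$ on $H^\circ$, and put $h=t(v)\in(0,1)$. For large $j$, let $y=\sum r_i^jb_i^j$ be a representation for $K_j$ of mass $\rho_{K_j}(x,y)$ that is tight at $x$, with vector $Y^j$. Along a subsequence $Y^j\to Y$, and the representations converge to a tight representation $\nu$ for $H$ of mass $h_H(y)$.

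We claim that $\nu$ gives positive weight to $v$. Take $\mu$ from Lemma \ref{lem:order} with $B=H^\circ$, and write $\Phi_\nu(\tau)=\int(t-\tau)_+d\nu$. Then $\Phi_\nu\le\Phi_\mu$. Since $\nu$ has minimal cost, and has the same mass and first moment as $\mu$,
\[
0\ge\int c(t)\,d\nu-\int c(t)\,d\mu=\int_{-h}^hc''(\tau)\big(\Phi_\nu(\tau)-\Phi_\mu(\tau)\big)\,d\tau .
\]
As $c''<0$, it follows that $\Phi_\nu=\Phi_\mu$ on $[-h,h]$. Now $y$ is a combination with positive coefficients of all the vertices $v'\sim u$. This is a representation $\nu'$ of mass $\ip uy=h_H(y)$ that gives positive weight to $v$. So $\Phi_\nu(\tau)=\Phi_\mu(\tau)\ge\Phi_{\nu'}(\tau)>0$ for all $\tau\in[-h,h)$, and the claim follows.

Hence for some $i$ we have $b_i^j\to v$ and $\lim r_i^j>0$. Put $b_{uv}^j=b_i^j$. The sum
\[
\sum_lr_l^j\big(1-\ip{a_u^j}{b_l^j}\big)=\rho_{K_j}(x,y)-h_{K_j}(y)
\]
has nonnegative terms, so \eqref{eq:good} gives (1). By \eqref{eq:tight}, $b_{uv}^j$ maximizes $\ip b{Y^j}-c(t(b))$ on $K_j^\circ$. It therefore maximizes the linear form given by the gradient $\xi_{uv}^j=Y^j-c'(t(b_{uv}^j))x$. The limit $\xi=Y-c'(h)x$ satisfies
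\[
\ip\xi{b-v}\le c(t(b))-c(h)-c'(h)(t(b)-h)<0\qquad\text{for all }b\in H^\circ\setminus\{v\},
\]
by \eqref{eq:tight} and strict concavity. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Suppose that no constant works. Then there are symmetric convex bodies $K_j$ whose distance to the set of Hanner polytopes is $1+d_j$, with $0<d_j\le n$, and for which $n!\,\Pp_\la(K_j)-M_\la^n=o(d_j)$. Passing to linear images and to a subsequence, we may assume that $K_j$ converges to a convex body $H$. Since $\Pp_\la$ is continuous, $H$ is a Hanner polytope by Theorem \ref{thm:main}.

Apply Lemma \ref{lem:contact} to $K_j$, and then to $K_j^\circ$. The second application provides points $b_v^j\in K_j^\circ$ and $a_{uv}^j\in K_j$ with
\[
b_{-v}^j=-b_v^j,\qquad b_v^j\to v,\qquad a_{uv}^j\to u,\qquad\ip{a_{uv}^j}{b_v^j}=1-o(d_j)\quad\text{for }u\sim v .
\]
Fix $u_0\sim v$. The limit of $\xi_{u_0v}^j$ can be written as $\sum_{u\sim v}\theta_uu$ with all $\theta_u>0$. The vertices $u\sim v$ span $\R^n$, so $\xi_{u_0v}^j=\sum_{u\sim v}\theta_u^ja_{uv}^j$ with $\theta_u^j\to\theta_u$. Since $b_{u_0v}^j$ maximizes this linear form on $K_j^\circ$,
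\[
\sum_{u\sim v}\theta_u^j\big(1-\ip{a_{uv}^j}{b_{u_0v}^j}\big)\le\sum_{u\sim v}\theta_u^j\big(1-\ip{a_{uv}^j}{b_v^j}\big)=o(d_j).
\]
For large $j$ every term on the left is nonnegative. Thus $\ip{a_{uv}^j}{b_{u_0v}^j-b_v^j}=o(d_j)$ for all $u\sim v$, and therefore $b_{u_0v}^j=b_v^j+o(d_j)$. Together with Lemma \ref{lem:contact}(1) and the symmetry of our choices, this gives
\begin{equation}\label{eq:matrix}
\ip{a_u^j}{b_v^j}=\ip uv+o(d_j)\qquad\text{for all vertices $u$ of $H$ and $v$ of $H^\circ$.}
\end{equation}

Choose vertices $v_1,\dots,v_n$ of $H^\circ$ that form a basis, and define $T_j$ by $T_jv_i=b_{v_i}^j$. Then $T_j$ tends to the identity. By \eqref{eq:matrix} for $v=v_1,\dots,v_n$ we have $T_j^\top a_u^j=u+o(d_j)$. Using \eqref{eq:matrix} again, $\ip{a_u^j}{b_v^j-T_jv}=o(d_j)$ for all $u$ and $v$, so $T_j^{-1}b_v^j=v+o(d_j)$. It follows that
\[
T_j^\top K_j\supset(1-o(d_j))H\qquad\text{and}\qquad(T_j^\top K_j)^\circ=T_j^{-1}K_j^\circ\supset(1-o(d_j))H^\circ .
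\]
Hence $d_{BM}(K_j,H)=1+o(d_j)$, contradicting the definition of $d_j$.
\end{proof}

\begin{remark}\label{rm:open}
We leave three questions open. First, the constant in Theorem \ref{thm:stab} comes from compactness and is not explicit. Second, the other part of \cite[Conjecture 1.1]{FVW} states that among all convex bodies the centered simplex minimizes $\Vol_K(B_K(0,R))$. Its limit as $R\to0$ is the general Mahler inequality, proved in \cite{OAI2}. Theorem \ref{thm:simplex} has the same extremal bodies, but it concerns Hilbert balls and does not prove that statement. Third, for unconditional bodies it is shown in \cite{FVW} that each even moment $\int_K\int_{K^\circ}\ip xy^{2k}\,dy\,dx$ is smallest for Hanner polytopes. For general symmetric bodies, Theorem \ref{thm:main} gives this for the generating function \eqref{eq:def}, but not term by term.
\end{remark}

\end{document}
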